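# The optimal power in the $A_p$ bound for bi-parameter singular integrals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bi-parameter Calderón–Zygmund operator has norm at most $C[w]_{A_p}^{2\max\{1,1/(p-1)\}}\log^{3/2}(e[w]_{A_p})$ on $L^p(w)$, $1<p<\infty$. The bound also holds with the smaller characteristic obtained from the slices of $w$, and in that form the power is optimal for every $p$. On $L^2(w)$ the best previous power was $4$. For paraproduct-free operators, where it was $3$, we also prove the bound $C[w]_{A_2}^2$ with no logarithm.

## 1. Introduction

Write $(x,y)$ for a point of $\mathbb R^{d_1}\times\mathbb R^{d_2}$ and $\langle f\rangle_E$ for an average. The product $A_p$ characteristic is
$$[w]_{A_p}=\sup_{I,J\text{ cubes}}\langle w\rangle_{I\times J}\langle w^{1-p'}\rangle_{I\times J}^{p-1}.$$
The slice characteristics are
$$[w]_{p,1}=\operatorname*{ess\,sup}_y\,[w(\cdot,y)]_{A_p},\qquad [w]_{p,2}=\operatorname*{ess\,sup}_x\,[w(x,\cdot)]_{A_p}.$$
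It is standard that $\max_i[w]_{p,i}\le [w]_{A_p}\le[w]_{p,1}[w]_{p,2}$.

By a *Journé operator* we mean an operator satisfying the hypotheses of Martikainen's $T1$ theorem [M, §2]. These are the full and partial kernel estimates with a Hölder exponent $\alpha>0$, weak boundedness, the diagonal BMO conditions, and membership of $T1,T^*1,T_11,T_1^*1$ in product BMO, where $T_1$ is the partial adjoint. The operator is *paraproduct-free* if only cancellative shifts occur in its dyadic representation, which is recalled in §2.

### Previous results

R. Fefferman [F] proved boundedness on $L^p(w)$. The arguments of Holmes, Petermichl and Wick [HPW] and of Barron and Pipher [BP] give large powers of the characteristic. The best bounds I know of are those of Di Plinio, Wick and Williams [DWW]:
$$\|T\|_{L^p(w)}\lesssim[w]_{A_p}^{\max\{3,\,2p/(p-1)\}}.$$
For paraproduct-free $T$ they obtain the power $\frac{2p-1}{p-1}$ for $\frac32<p\le2$ and $\frac{p+1}{p-1}$ for $2\le p<3$. For the remaining $p$ they obtain $2\max\{1,\frac1{p-1}\}$, and only there does their bound match the tensor product examples. The one-parameter proofs do not carry over, since sparse domination by rectangles fails [BCOR].

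### New results

**Theorem 1.** Let $T$ be a Journé operator, $1<p<\infty$, and $w$ a product $A_p$ weight. Put $Q_i=[w]_{p,i}$. Then
$$\|T\|_{L^p(w)\to L^p(w)}\le C_{T,p}\,(Q_1Q_2)^{\max\{1,\frac1{p-1}\}}\log^{\nu}(eQ_1Q_2),$$
where $\nu=3/2$ in general and $\nu=1/2$ if $T$ is paraproduct-free. In particular,
$$\|T\|_{L^p(w)\to L^p(w)}\le C_{T,p}\,[w]_{A_p}^{2\max\{1,\frac1{p-1}\}}\log^{\nu}(e[w]_{A_p}).$$
In the first inequality, neither the power of $Q_1$ nor that of $Q_2$ can be lowered, for any $p$.

**Theorem 2.** If $T$ is paraproduct-free, then $\|T\|_{L^2(w)\to L^2(w)}\le C_T[w]_{A_2}^2$.

Theorem 1 lowers the general power of [DWW] for every $p$. It lowers their paraproduct-free power throughout the range $\frac32<p<3$ that they left open.

I do not know whether the logarithm in Theorem 1 is necessary. Also, optimality comes from tensor products, as in [DWW], and therefore refers to the slice characteristics. The optimal power of $[w]_{A_p}$ itself is unknown even for the strong maximal function [L, OR].

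The arXiv version of [DWW] omits the diagonal BMO conditions. Some such condition is needed, as one sees by tensoring the Hilbert transform with a weakly bounded singular integral $U$ for which $U1\notin\mathrm{BMO}$.

### Method

The main new step is Proposition 5, an unweighted one-parameter inequality. Roughly, it says that
$$|\langle Uf,g\rangle|\lesssim L^{\nu}\int\big(|g|\,Sf+|f|\,Sg\big)+2^{-L}(\text{error}),$$
with one square function $S$ serving all dyadic model operators $U$ of a given complexity. Each main term contains only one square function, so it costs one factor $Q_1$. Moreover, $f\mapsto Sf(x)$ is equivalent to a uniformly convex seminorm. This preserves the cancellation in the second variable, which then costs one factor $Q_2$. The error has a crude polynomial bound, and taking $L$ of order $\log(eQ_1Q_2)$ makes it harmless.

## 2. Notation and quoted results

Implicit constants may depend on the dimensions, $p$ and $T$. A *step function* is a finite linear combination of indicators of dyadic cubes or rectangles.

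Fix a dyadic grid in $\mathbb R^d$ and an integer $k\ge1$. Let $\mathrm{ch}_i(K)$ be the dyadic subcubes of $K$ of side $2^{-i}\ell(K)$. Put
$$D_Kf=\sum_{K'\in\mathrm{ch}_k(K)}(\langle f\rangle_{K'}-\langle f\rangle_K)1_{K'},\qquad \delta_K(f)=\langle|D_Kf|\rangle_K,\qquad Sf=\Big(\sum_K\delta_K(f)^21_K\Big)^{1/2}.$$
Both $\delta_K$ and $S$ increase with $k$. We write $M$ for the dyadic maximal operator. Since $D_K$ is self-adjoint, for real $g$ the function $\xi_K(g)=D_K(\operatorname{sgn}D_Kg)$ satisfies
$$|\xi_K(g)|\le2,\qquad \int \xi_K(g)\,g=|K|\,\delta_K(g).\tag{1}$$

If $u$ takes values in a finite-dimensional space with a seminorm $N$, put $\delta^N_K(u)=\langle N(D_Ku)\rangle_K$. Then $\delta_K^N(u)\le2\langle N(u)\rangle_K$. Let $h_I$ denote a cancellative $L^2$-normalized Haar function; as usual, finite sums over Haar signatures are suppressed. For $0\le i<k$ and $I\in\mathrm{ch}_i(K)$ we have $\langle u,h_I\rangle=\langle D_Ku,h_I\rangle$. Hence
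$$\sum_{I\in\mathrm{ch}_i(K)}|I|^{1/2}N(\langle u,h_I\rangle)\le|K|\,\delta_K^N(u).\tag{2}$$

We use the following known facts. The first four concern one parameter.

**(F1)** [B] The Hardy–Littlewood maximal operator has norm $\lesssim[v]_{A_p}^{1/(p-1)}$ on $L^p(v)$. For each $Q\ge1$ there is a power weight $v$ with $[v]_{A_p}\approx Q$ for which a Riesz transform has norm $\gtrsim Q^{\max\{1,1/(p-1)\}}$.

**(F2)** [HL, Theorem 1.1] Let $\mathcal S$ be a sparse family, meaning that its cubes $P$ have pairwise disjoint subsets of measure at least $|P|/2$. Suppose that $\sup_K\langle v_1\rangle_K\langle v_2\rangle_K$, $[v_1]_{A_2}$ and $[v_2]_{A_2}$ are all at most $Q$. Then
$$\sum_{P\in\mathcal S}|P|\langle|f|\rangle_P\langle|g|\rangle_P\lesssim Q\,\|f\|_{L^2(1/v_1)}\|g\|_{L^2(1/v_2)}.$$
This is the two-weight $A_2$–$A_\infty$ bound combined with $[v]_{A_\infty}\lesssim[v]_{A_2}$. Until §6 we need only the case $v_1v_2=1$.

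**(F3)** [HP] The sharp reverse Hölder inequality gives $v(E)\le2(|E|/|P|)^{c/[v]_{A_2}}v(P)$ for subsets $E$ of a cube $P$.

**(F4)** (John–Nirenberg.) If $a_K\ge0$ and $\sum_{K\subset P}a_K|K|\le|P|$ for all dyadic $P$, then $\int_P\exp(c\sum_{K\subset P}a_K1_K)\lesssim|P|$.

**(F5)** ($H^1$–BMO duality.) In one or two parameters,
$$\sum_R|\langle\mathsf b,h_R\rangle c_R|\lesssim\|\mathsf b\|_{\rm BMO}\int\Big(\sum_R|c_R|^2\frac{1_R}{|R|}\Big)^{1/2}.$$

**(F6)** (Representation theorem [M]; see also [HPW].) For a Journé operator and $f,g$ in a dense class of test functions,
$$\langle Tf,g\rangle=C_T\,\mathbb E\sum_{i,i',l,l'\ge0}2^{-\frac\alpha2(\max(i,i')+\max(l,l'))}\langle V^{ii'll'}f,g\rangle .$$
The expectation is over pairs of dyadic grids, and each $V^{ii'll'}$ is a sum of boundedly many model operators. Put
$$f_J(x)=\int f(x,y)h_J(y)\,dy,\qquad \bar f_J(x)=\langle f(x,\cdot)\rangle_J.$$
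Up to adjoints and interchange of the variables, the model operators are as follows.

*Shifts and partial paraproducts* have the form
$$\langle Vf,g\rangle=\sum_Y\sum_{J\in\mathrm{ch}_l(Y)}\sum_{J'\in\mathrm{ch}_{l'}(Y)}\frac{\sqrt{|J||J'|}}{|Y|}\,U_{JJ'}(f_J,g_{J'}).\tag{3}$$
For a shift,
$$U_{JJ'}(\varphi,\psi)=\sum_K\sum_{I\in\mathrm{ch}_i(K)}\sum_{I'\in\mathrm{ch}_{i'}(K)}\epsilon_{II'JJ'}\frac{\sqrt{|I||I'|}}{|K|}\langle\varphi,h_I\rangle\langle\psi,h_{I'}\rangle,\qquad|\epsilon_{II'JJ'}|\le1.$$
For a partial paraproduct, $U_{JJ'}(\varphi,\psi)=\sum_I\langle\mathsf b_{JJ'},h_I\rangle\langle\varphi\rangle_I\langle\psi,h_I\rangle$ with $\|\mathsf b_{JJ'}\|_{\rm BMO}\le1$.

*Full paraproducts* have one of the forms
$$\sum_{I,J}\langle\mathsf b,h_I\otimes h_J\rangle\langle\bar f_J\rangle_I\langle g_J,h_I\rangle,\qquad \sum_{I,J}\langle\mathsf b,h_I\otimes h_J\rangle\langle f_J\rangle_I\langle\bar g_J,h_I\rangle,\tag{4}$$
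with $\mathsf b$ in the unit ball of dyadic product BMO.

## 3. Two lemmas

The first lemma is a form of the Chang–Wilson–Wolff inequality [CWW] and of Wilson's weighted consequence of it [W].

**Lemma 3.** For finitely many cubes $K$, let $\phi_K$ be real, supported in $K$, of mean zero and constant on each cube of $\mathrm{ch}_k(K)$, with $|\phi_K|\le c_K$. Put $\phi=\sum\phi_K$ and $s=(\sum c_K^21_K)^{1/2}$. For $q\in\{1,2\}$, $t\ge8$ and $v\in A_2$,
$$\|(|\phi|-t\sqrt k\,s)_+\|_q\lesssim ke^{-ct^2}\|s\|_q,\qquad \|\phi\|_{L^2(v)}\lesssim k[v]_{A_2}^{1/2}\|s\|_{L^2(v)}.$$
If $k=1$, one may replace $|\phi|$ by $\phi^*=\sup_n|\sum_{\ell(K)>2^{-n}}\phi_K|$.

*Proof.* Split the generations into residue classes modulo $k$. The square functions of the classes sum to at most $\sqrt k\,s$. So it suffices to treat one class, with $\phi^*$ in place of $|\phi|$ and no factors of $k$. Within a class, the partial sums form a martingale whose increments have predictable bounds.

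The set $\{\phi^*>\lambda\}$ is the disjoint union of the cubes $P$ on which a partial sum first exceeds $\lambda$ in modulus. That partial sum has modulus at most $\lambda+s$. On $P$, let $\psi_n$ be the martingale of subsequent increments, and $s_n^2$ the sum of their squared bounds. By Hoeffding's lemma, $\exp(\pm\theta\psi_n-\theta^2s_n^2/2)$ are supermartingales. The maximal inequality with $\theta=1/(2\varepsilon^2\lambda)$ gives, for $\varepsilon\le1/2$,
$$|P\cap\{\phi^*>2\lambda,\ s\le\varepsilon\lambda\}|\le|P\cap\{\psi^*>\lambda/2,\ s\le\varepsilon\lambda\}|\le2e^{-1/(8\varepsilon^2)}|P|.\tag{5}$$
Take $\varepsilon=4/t$, multiply by $\lambda^q$, and sum over $P$ and $\lambda\in2^{\mathbb Z}$. This gives
$$\|\phi^*1_{\{\phi^*>ts\}}\|_q\lesssim e^{-ct^2}\|\phi^*\|_q.$$
A large fixed $t$ yields $\|\phi^*\|_q\lesssim\|s\|_q$ by absorption, and the first claim follows. For the second, transfer (5) to the measure $v$ by (F3), and absorb with $t=C[v]_{A_2}^{1/2}$. ∎

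Call a seminorm $N$ *admissible* if it is comparable, with dimensional constants, to a seminorm $\tilde N$ satisfying
$$\tilde N(\zeta)^2+k^{-1}\tilde N(\eta)^2\le\tfrac12\big(\tilde N(\zeta+\eta)^2+\tilde N(\zeta-\eta)^2\big).\tag{6}$$
The absolute value is admissible. On any finite-dimensional space of step functions, so are
$$\varphi\mapsto\delta_K(\varphi)\qquad\text{and}\qquad\varphi\mapsto S\varphi(x)$$
for fixed $K$ and $x$. To see this, let $q=1+1/k$. Since $D_K\varphi$ is constant on $2^{kd}$ cubes of equal size,
$$\delta_K(\varphi)\le\langle|D_K\varphi|^q\rangle_K^{1/q}\le2^{kd/q'}\delta_K(\varphi)\le 2^d\delta_K(\varphi).$$
The $L^q$ norm satisfies (6), with constant $q-1=1/k$, by [BCL]. Finally, (6) is preserved by $\ell^2$ sums.

The next lemma adapts the sparse domination argument of [CDO].

**Lemma 4.** Let $N,N'$ be admissible, let $u,u'$ be vector-valued step functions, and let $\mathcal A$ be a finite family of cubes. There is a sparse family $\mathcal S$ such that both
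$$\sum_{K\in\mathcal A}|K|\,\delta_K^N(u)\,\delta_K^{N'}(u')\qquad\text{and}\qquad\int\Big(\sum_{K\in\mathcal A}\delta^N_K(u)^2\langle N'(u')\rangle_K^21_K\Big)^{1/2}$$
are $\lesssim k^3\sum_{P\in\mathcal S}|P|\langle N(u)\rangle_P\langle N'(u')\rangle_P$.

*Proof.* Refine the dyadic filtration by bisecting one coordinate at a time, and let $u_n$ be the resulting martingale. By (6) and telescoping,
$$\sum_n\int\tilde N(u_{n+1}-u_n)^2\le k\int\tilde N(u)^2.$$
The sum of $D_Ku$ over one generation consists of $kd$ consecutive differences, and each difference is used by $k$ generations. Hence
$$\sum_K|K|\,\delta_K^N(u)^2\lesssim k^3\int N(u)^2.\tag{7}$$

Start from the maximal cubes of $\mathcal A$. Given a selected cube $P$, put $m=\langle N(u)\rangle_P$ and $m'=\langle N'(u')\rangle_P$. Select the maximal $P'\subset P$ with $\langle N(u)\rangle_{P'}>4m$ or $\langle N'(u')\rangle_{P'}>4m'$. These cover at most half of $P$, so iteration produces a sparse family.

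Let $\mathcal A_P$ consist of the cubes of $\mathcal A$ contained in $P$ but in no $P'$. Write
$$u1_P=u_0+\sum_{P'}u_{P'},\qquad u_{P'}=(u-\langle u\rangle_{P'})1_{P'},$$
so that $N(u_0)\lesssim m$. For $K\in\mathcal A_P$, the function $D_Ku_{P'}$ vanishes unless $K$ is one of the first $k$ ancestors of $P'$. Together with (7), this gives
$$\sum_{K\in\mathcal A_P}|K|\,\delta_K^N(u_0)^2\lesssim k^3m^2|P|,\qquad\sum_{K\in\mathcal A_P}|K|\,\delta^N_K(u-u_0)\lesssim km|P|.$$
Also, $\delta_K^N(u)$, $\delta_K^N(u_0)$ and $\langle N(u)\rangle_K$ are $\lesssim m$ for $K\in\mathcal A_P$. The same statements hold for $u'$.

Use Cauchy–Schwarz for the terms involving only $u_0,u_0'$, and the $\ell^1$ bound for the other terms. The contribution of $\mathcal A_P$ to either expression is then $\lesssim k^3mm'|P|$. ∎

One consequence is the weighted bound
$$\|Sf\|_{L^2(v)}\lesssim k^3[v]_{A_2}\|f\|_{L^2(v)}.\tag{8}$$
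Indeed, by (2), Lemma 4, (F2) and duality, the right side bounds the $L^2(v)$ norm of $\sum_{K\in\mathcal A}\pm\delta_K(f)|K|^{1/2}h_K$. Square and average over the signs.

## 4. The key inequality

Let $f_j,g_j$ be finitely many real step functions on $\mathbb R^d$. Let $\{r,\tilde r\}=\{2,\infty\}$ and $L\ge kd$. Put $A=S$ if $r=2$, and $A=M$ if $r=\infty$. With sequence norms taken in $j$, define
$$F=\|Mf_j+Sf_j\|_{\ell^r},\qquad G=\|Mg_j+Sg_j\|_{\ell^{\tilde r}},$$
$$H=\|g_j\,Af_j\|_{\ell^2},\qquad H'=\|f_j\,Sg_j\|_{\ell^2},$$
$$\mathcal R=\int\big(H+H'+2^{-L}MF\cdot MG\big).$$

**Proposition 5.** The following hold, with constants independent of the number of functions.

(a) For a single pair $f,g$, with $r=2$,
$$\sum_K|K|\,\delta_K(f)\,\delta_K(g)\lesssim kL^{1/2}\,\mathcal R.$$

(b) For $k=1$ and either value of $r$,
$$\int\Big(\sum_{j,K}\langle f_j\rangle_K^2\,\delta_K(g_j)^21_K\Big)^{1/2}\lesssim L^{3/2}\,\mathcal R.$$

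*Proof.* It suffices to sum over a finite family $\mathcal A$ of cubes with nonzero contributions. Put $\Lambda=2^L$. Take $t=C\sqrt L\ge8$, with $C$ so large that each factor $e^{-ct^2}$ below is at most $\Lambda^{-10}$.

**Step 1: sorting the cubes.** Let $m_F(K)=\sup_{K'\supseteq K}\langle F\rangle_{K'}$, and define $m_G$ likewise. These are positive on $\mathcal A$. They decrease to zero as $K$ grows, because $F,G\in L^2$. For $a,b\in\mathbb Z$ put
$$\mathcal A_{ab}=\{K\in\mathcal A:\ \Lambda^a<m_F(K)\le\Lambda^{a+1},\ \ \Lambda^b<m_G(K)\le\Lambda^{b+1}\}.$$
These cubes lie in $\Omega_{a,b}=\{MF>\Lambda^a,\ MG>\Lambda^b\}$.

For $K\in\mathcal A_{ab}$, let $K^\flat\supseteq K$ be the largest cube with $m_F>\Lambda^{a-3}$ and $m_G>\Lambda^{b-3}$. Say that $K$ has *type F* if the parent of $K^\flat$ has $m_F\le\Lambda^{a-3}$. Otherwise that parent has $m_G\le\Lambda^{b-3}$, and we say that $K$ has *type G*. Let $Z_{ab}$ and $Z'_{ab}$ be the unions of the cubes of $\mathcal A_{ab}$ of type F and type G respectively.

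*For fixed $a$, a point lies in at most four of the sets $Z_{ab}$.* Suppose that $K\in\mathcal A_{ab}$ meets $K'\in\mathcal A_{ab'}$ with $b'\le b-4$. Then $m_G(K')\le\Lambda^{b-3}$, so $K^\flat\subsetneq K'$. The parent of $K^\flat$ is thus contained in $K'$, and so has $m_F>\Lambda^a$. Hence $K$ is not of type F, which proves the claim. In the same way, for fixed $b$ a point lies in at most four of the sets $Z'_{ab}$.

Define
$$\mathcal E_{ab}=\Lambda^{a+b-1}|\Omega_{a,b}|+\Lambda^{a+b-7}|\Omega_{a-3,b-3}|,$$
$$\Gamma_{ab}=\int_{Z_{ab}}\min(H,\Lambda^{a+1}G)+\mathcal E_{ab},\qquad\Gamma'_{ab}=\int_{Z'_{ab}}\min(H',\Lambda^{b+1}F)+\mathcal E_{ab}.$$
We claim that
$$\sum_{a,b}(\Gamma_{ab}+\Gamma'_{ab})\lesssim\mathcal R.\tag{9}$$
Summing geometric series gives $\sum\mathcal E_{ab}\lesssim\Lambda^{-1}\int MF\cdot MG$. If $x\in Z_{ab}$, then $\Lambda^a<MF(x)$. For the two largest integers $a$ satisfying this inequality, bound the minimum by $H(x)$. For the others, the terms $\Lambda^{a+1}G(x)$ sum to at most $2\Lambda^{-1}MF(x)G(x)$. The overlap bound now gives (9) for $\Gamma$, and the argument for $\Gamma'$ is symmetric.

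**Step 2: two local observations.** Fix $a,b$ and write $Z=Z_{ab}$. Let $\mathcal F$ be the family of type F cubes in $\mathcal A_{ab}$. Let $\mathcal W$ be the finite family of all cubes $K'$ with $K\subseteq K'\subseteq K^\flat$ for some $K\in\mathcal A_{ab}$. The cubes of $\mathcal W$ lie in $\Omega_{a-3,b-3}$, and they satisfy $m_F\le\Lambda^{a+1}$ and $m_G\le\Lambda^{b+1}$. Put
$$s_j=\Big(\sum_{K\in\mathcal W}\delta_K(f_j)^21_K\Big)^{1/2},\qquad\mu_j=\max_{K\in\mathcal W}|\langle f_j\rangle_K|1_K,$$
and define $s_j'$ like $s_j$, with $g_j$ in place of $f_j$.

If $K$ is the smallest cube of $\mathcal W$ containing $x$, then $s_j(x)\le Sf_j$ and $\mu_j(x)\le Mf_j$ throughout $K$. Taking sequence norms and averaging over $K$ gives
$$\|s_j\|_{\ell^r}\le\Lambda^{a+1},\qquad\|\mu_j\|_{\ell^r}\le\Lambda^{a+1},\qquad\text{and likewise}\quad\|s'_j\|_{\ell^{\tilde r}}\le\Lambda^{b+1}.\tag{10}$$

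Call a function *coarse* if it is measurable with respect to the algebra generated by the cubes of $\mathrm{ch}_k(K)$, $K\in\mathcal W$. Consider the maximal cubes $P$ with $\langle G\rangle_P>\Lambda^{b+2}$. Let $\tilde g_j$ equal $\langle|g_j|\rangle_P$ on each such $P$, and $|g_j|$ elsewhere.

A cube that meets some $K\in\mathcal W$ and has side at least $2^{-k}\ell(K)$ has $G$-average at most $2^{kd}\Lambda^{b+1}\le\Lambda^{b+2}$. So coarse functions are constant on each $P$. Therefore
$$\int h|g_j|=\int h\tilde g_j\quad\text{for coarse }h,\qquad\|\tilde g_j\|_{\ell^{\tilde r}}\le2^d\Lambda^{b+2}.\tag{11}$$
The symmetric statement holds for $f_j$. Every auxiliary function integrated against $|g_j|$ or $|f_j|$ below is coarse.

**Step 3: proof of (a).** We drop the index $j$. By (1), the contribution of $\mathcal F$ equals $\int\phi g$, where
$$\phi=\sum_{K\in\mathcal F}\delta_K(f)\xi_K(g).$$
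Let $e=(|\phi|-2t\sqrt k\,s)_+$. Lemma 3 and (10) give $\|e\|_1\lesssim k\Lambda^{-10}\Lambda^{a+1}|Z|$. By (11),
$$\int\phi g\le2t\sqrt k\int_Zs|g|+\int e\tilde g\lesssim t\sqrt k\int_Z\min(H,\Lambda^{a+1}G)+k\Lambda^{a+b-7}|Z|\lesssim kt\,\Gamma_{ab}.$$
By symmetry, the type G cubes contribute $\lesssim kt\,\Gamma_{ab}'$. Now (9) proves (a).

**Step 4: linearization of (b).** Put
$$c_{jK}=|\langle f_j\rangle_K|\,\delta_K(g_j),\qquad\mathcal C=\Big(\sum_j\sum_{K\in\mathcal A}c_{jK}^21_K\Big)^{1/2},\qquad\beta_{jK}=c_{jK}\langle\mathcal C^{-1}\rangle_K,$$
with $\beta_{jK}=0$ if $c_{jK}=0$. Then
$$\int\mathcal C=\sum_{j,K}|K|\,\beta_{jK}\,c_{jK}.\tag{12}$$
By Jensen's inequality, for every cube $P$,
$$\sum_j\sum_{K\subset P}\beta_{jK}^2|K|\le\sum_j\sum_{K\subset P}c_{jK}^2\int_K\mathcal C^{-2}\le|P|.$$
Let $\gamma_j=(\sum_{K\in\mathcal F}\beta_{jK}^21_K)^{1/2}$ and $\gamma=\|\gamma_j\|_{\ell^2}$. These are supported in $Z$. Applying the last bound and (F4) on the maximal cubes of $\mathcal F$, we obtain
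$$\int\gamma^2\le|Z|,\qquad\int_{\{\gamma>t\}}\gamma\lesssim\Lambda^{-10}|Z|.\tag{13}$$

Suppose that $u_j$ are coarse, with $0\le u_j\le Af_j$ and $\|u_j\|_{\ell^r}\le\Lambda^{a+1}$. Then
$$\sum_j\int\gamma_ju_j|g_j|\lesssim t\,\Gamma_{ab}.\tag{14}$$
Indeed, on $\{\gamma\le t\}$ the sum of the integrands is at most $t1_Z\min(H,\Lambda^{a+1}G)$. On $\{\gamma>t\}$, (11) and (13) bound the integral by $C\Lambda^{a+b-7}|Z|$.

The type G cubes are now easy. Let $\gamma_j'$ be the analogue of $\gamma_j$ for those cubes. Since $|K||\langle f_j\rangle_K|\le\int_K|f_j|$, their contribution to (12) is at most
$$\sum_j\int\gamma_j's_j'|f_j|\lesssim t\,\Gamma'_{ab},$$
by the argument for (14) with $f$ and $g$ interchanged.

**Step 5: type F cubes in (b).** Their contribution to (12) is $\sum_j\int\phi_jg_j$, where
$$\phi_j=\sum_{K\in\mathcal F}\beta_{jK}|\langle f_j\rangle_K|\,\xi_K(g_j).$$
Put $e_j=(|\phi_j|-2t\gamma_j\mu_j)_+$. Let $q\in\{1,2\}$ be conjugate to $\tilde r$, so that $1/q=1/2+1/r$. By Lemma 3, Hölder's inequality in $j$, (10) and (13),
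$$\Big(\sum_j\|e_j\|_q^q\Big)^{1/q}\lesssim\Lambda^{-10}\Lambda^{a+1}\|\gamma\|_q\le\Lambda^{a-9}|Z|^{1/q}.$$
The $e_j$ are supported in $Z$, so (11) gives $\sum_j\int e_j|g_j|\lesssim\Lambda^{a+b-7}|Z|$. Thus
$$\sum_j\int\phi_jg_j\lesssim t\sum_j\int\gamma_j\mu_j|g_j|+\mathcal E_{ab}.\tag{15}$$
If $r=\infty$, then (14) with $u_j=\mu_j$ bounds this by $Ct^2\Gamma_{ab}$.

If $r=2$, we must still replace $\mu_j$ by $s_j$. For $x\in K\in\mathcal F$, the cubes of $\mathcal W$ containing $x$ form an unbroken chain with top $K^\flat$. Put $\rho_j(x)=|\langle f_j\rangle_{K^\flat}|$. Since $K$ has type F,
$$\|\rho_j(x)\|_{\ell^2}\le\langle F\rangle_{K^\flat}\le2^d\Lambda^{a-3}.$$
As $k=1$, telescoping along the chain gives $\mu_j\le\rho_j+\psi_j^*$ on $Z$, where $\psi_j=\sum_{K\in\mathcal W}D_Kf_j$. Also $|D_Kf_j|\le2^d\delta_K(f_j)$. With $e_j'=(\psi_j^*-2^dts_j)_+$, Lemma 3 and (10) yield
$$\mu_j\le\rho_j+2^dt\,s_j+e_j'\ \text{ on }Z,\qquad\Big(\sum_j\|e_j'\|_2^2\Big)^{1/2}\lesssim\Lambda^{a-9}|\Omega_{a-3,b-3}|^{1/2}.$$
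By (11), (13) and Cauchy–Schwarz,
$$\sum_j\int\gamma_j(\rho_j+e_j')|g_j|\lesssim\Lambda^{b+2}\big(\Lambda^{a-3}|Z|+\Lambda^{a-9}|\Omega_{a-3,b-3}|\big)\le\mathcal E_{ab}.$$
The term containing $s_j$ is covered by (14). So (15) is $\lesssim t^3\Gamma_{ab}$. Summing by (9) proves (b). ∎

## 5. Proof of Theorem 1

We first take $p=2$ and put $\sigma=1/w$. For a model operator $V$, let $k=1+\max(i,i',l,l')$, with $k=1$ for full paraproducts. We will show that
$$\|V\|_{L^2(w)\to L^2(w)}\lesssim k^{15}\,Q_1Q_2\log^{\nu}(eQ_1Q_2),\tag{16}$$
with $\nu=1/2$ for shifts and $\nu=3/2$ otherwise. This bound is invariant under adjoints and interchange of the variables, and it is summable in (F6).

By truncation and density, assume that the sums defining $V$ are finite and that $f,g$ are real step functions with $\|f\|_{L^2(w)}=\|g\|_{L^2(\sigma)}=1$. Subscripts on $M$ and $S$ indicate the variable in which they act. By (F1), (8) and Fubini's theorem, $M_i$ and $S_i$ have norms $\lesssim k^3Q_i$ on $L^2(w)$ and on $L^2(\sigma)$. Set
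$$L=2k(d_1+d_2)+3\log_2(Q_1Q_2).$$

The function $\mathbf f(y)=f(\cdot,y)$ takes values in a finite-dimensional space of step functions. For each $x$ we give this space the admissible seminorm $N_x(\varphi)=S\varphi(x)$. Then $N_x(\mathbf f(y))=S_1f(x,y)$. We do the same for $g$.

### Shifts and partial paraproducts

For a shift, apply (2) and Proposition 5(a) to each $U_{JJ'}$. For a partial paraproduct, apply (F5), (2) and Proposition 5(b) with a single pair and $r=2$; then use that $S$ increases with $k$. Writing $\mathcal M\varphi=M(M\varphi+S\varphi)$, in both cases we obtain
$$|U_{JJ'}(f_J,g_{J'})|\lesssim kL^\nu\int\big(|g_{J'}|\,Sf_J+|f_J|\,Sg_{J'}+2^{-L}\mathcal Mf_J\,\mathcal Mg_{J'}\big)\,dx.$$
Insert this in (3), and write the resulting bound as $kL^\nu(X_1+X_2+2^{-L}X_3)$.

For $X_1$, fix $x$ and apply (2), Lemma 4 and (F2) in the variable $y$:
$$\begin{aligned}X_1&\le\int\sum_Y|Y|\,\delta_Y^{N_x}(\mathbf f)\,\delta_Y(g(x,\cdot))\,dx\\&\lesssim k^3Q_2\int\|S_1f(x,\cdot)\|_{L^2(w(x,\cdot))}\|g(x,\cdot)\|_{L^2(\sigma(x,\cdot))}\,dx\lesssim k^6Q_1Q_2.\end{aligned}$$
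The term $X_2$ is symmetric.

For $X_3$ a crude estimate suffices. For almost every $y$,
$$\int\mathcal Mf_J\,\mathcal Mg_{J'}\,dx\lesssim k^6Q_1^4\,\|f_J\|_{L^2(w(\cdot,y))}\|g_{J'}\|_{L^2(\sigma(\cdot,y))}.$$
Average this over $y\in Y$. Use $|J|^{1/2}|f_J(x)|\le|Y|\,\delta_Y(f(x,\cdot))$, the same bound for $g$, and the fact that each $Y$ has at most $2^{2kd_2}$ pairs $(J,J')$. Cauchy–Schwarz then gives
$$X_3\lesssim2^{2kd_2}k^6Q_1^4\,\|S_2f\|_{L^2(w)}\|S_2g\|_{L^2(\sigma)}\lesssim2^{2kd_2}k^{12}Q_1^4Q_2^2.$$
Hence $2^{-L}X_3\lesssim k^{12}Q_1Q_2$, and (16) follows.

### Full paraproducts

Now $k=1$. Put $f_J^\circ=|J|^{-1/2}f_J$, and define $g_J^\circ$ likewise. By (F5) and (2), both forms in (4) are bounded by a constant times
$$\iint\Big(\sum_{J\ni y}\sum_I\langle\varphi_J\rangle_I^2\,\delta_I(\psi_J)^21_I(x)\Big)^{1/2}dx\,dy.$$
For the first form, $(\varphi_J,\psi_J)=(\bar f_J,g_J^\circ)$ and we take $r=\infty$. For the second, $(\varphi_J,\psi_J)=(f_J^\circ,\bar g_J)$ and we take $r=2$. For each $y$, apply Proposition 5(b) to the families indexed by $J\ni y$.

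The main terms have the form $\iint(\sum_J\tau_J(x)^21_J(y))^{1/2}\,dx\,dy$, where $\tau_J$ is one of
$$|g_J^\circ|\,M\bar f_J,\qquad|\bar f_J|\,Sg_J^\circ,\qquad|\bar g_J|\,Sf_J^\circ,\qquad|f_J^\circ|\,S\bar g_J.$$
By (2),
$$|f_J^\circ(x)|\le\delta_J(f(x,\cdot)),\qquad Sf_J^\circ(x)\le\delta_J^{N_x}(\mathbf f).$$
By Minkowski's inequality, $|\bar f_J(x)|$, $M\bar f_J(x)$ and $S\bar f_J(x)$ are at most the averages over $J$ of $|f(x,\cdot)|$, $M_1f(x,\cdot)$ and $S_1f(x,\cdot)$ respectively. The same bounds hold for $g$.

So for fixed $x$, each integral in $y$ is bounded by an expression of the second kind in Lemma 4. Applying that lemma and (F2) costs a factor $Q_2$. In each of the four terms, exactly one of $f,g$ carries an operator $M_1$ or $S_1$, which costs a factor $Q_1$ after Cauchy–Schwarz in $x$. Thus each main term is $\lesssim Q_1Q_2$.

It remains to bound the error term $2^{-L}\iint M_1F\cdot M_1G$. If $\varphi_J=\bar f_J$, then $F\le M_2(M_1f+S_1f)$. If $\varphi_J=f_J^\circ$, then
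$$\iint F^2w\lesssim Q_1^2\iint\sum_J|f_J^\circ(x)|^21_J(y)\,w\le Q_1^2\|S_2f\|^2_{L^2(w)}.$$
In both cases $\|F\|_{L^2(w)}\lesssim Q_1Q_2$, and similarly $\|G\|_{L^2(\sigma)}\lesssim Q_1Q_2$. The error is therefore $\lesssim2^{-L}Q_1^4Q_2^2\le Q_1Q_2$. This proves (16), and with it Theorem 1 for $p=2$.

### Other exponents

We use Duoandikoetxea's form of extrapolation [D], keeping the two variables separate. Let $p>2$, $\sigma=w^{1-p'}$, $Q_i=[w]_{p,i}$ and $\|g\|_{L^{p'}(\sigma)}=1$. Let $\mathsf M_i$ be the Hardy–Littlewood maximal operator in the $i$-th variable. By (F1), its norm on $L^{p'}(\sigma)$ is at most $CQ_i$. Put
$$u=\sum_{n\ge0}\Big(\frac{\mathsf M_1}{4CQ_1}+\frac{\mathsf M_2}{4CQ_2}\Big)^n|g|.$$
Then $u>0$, $u\ge|g|$, $\|u\|_{L^{p'}(\sigma)}\le2$ and $\mathsf M_iu\le4CQ_iu$.

Let $\theta=1/(p-1)$ and $W=u^{1-\theta}w^\theta$. On a cube $P$ of a slice in the $i$-th variable, Hölder's inequality gives
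$$\langle W\rangle_P\langle W^{-1}\rangle_P\le\Big(\frac{\langle u\rangle_P}{\operatorname{ess\,inf}_Pu}\Big)^{1-\theta}\langle w\rangle_P^\theta\langle\sigma\rangle_P\lesssim Q_i.$$
So $[W]_{2,i}\lesssim Q_i$. Moreover,
$$\int|g|^2W^{-1}\le\int u^{p'}\sigma\lesssim1,\qquad\int|f|^2W\le\|f\|_{L^p(w)}^2\Big(\int u^{p'}\sigma\Big)^{1-2/p}\lesssim\|f\|_{L^p(w)}^2.$$
The $L^2(W)$ estimate now gives the required bound for $|\langle Tf,g\rangle|$. For $p<2$, apply this to $T^*$ on $L^{p'}(\sigma)$, and use $[\sigma]_{p',i}=[w]_{p,i}^{1/(p-1)}$.

### Optimality

Let $T$ be a tensor product of Riesz transforms, and let $w=v_1\otimes v_2$ with $v_1,v_2$ the power weights of (F1). Then $[w]_{p,i}=[v_i]_{A_p}$. Testing on tensor products gives
$$\|T\|_{L^p(w)\to L^p(w)}\gtrsim([w]_{p,1}[w]_{p,2})^{\max\{1,1/(p-1)\}},$$
and the two characteristics can be made large independently. ∎

## 6. Proof of Theorem 2

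We first record a one-parameter estimate. For $v\in A_2$ and real $\varphi$,
$$\sum_Y|Y|\frac{\delta_Y(\varphi)^2}{\langle v\rangle_Y}\lesssim k^2[v]_{A_2}\int\frac{\varphi^2}{v}.\tag{17}$$
Let $\Sigma$ be a finite partial sum of the left side, and put $\phi=\sum_Y\delta_Y(\varphi)\langle v\rangle_Y^{-1}\xi_Y(\varphi)$, summed over the same cubes. Then $\Sigma=\int\phi\varphi$ by (1). Lemma 3 gives $\|\phi\|_{L^2(v)}\lesssim k[v]_{A_2}^{1/2}\Sigma^{1/2}$, and Cauchy–Schwarz proves (17).

Now let $V$ be a shift, with $f,g,\sigma$ as in the proof of (16). This time regard $f$ and $g$ as vector-valued functions of $x$, with the admissible seminorm $N_Y=\delta_Y$. Using (2) in both variables,
$$|\langle Vf,g\rangle|\le\sum_Y|Y|\sum_K|K|\,\delta_K^{N_Y}(f)\,\delta_K^{N_Y}(g).$$

Put $w_Y(x)=\langle w(x,\cdot)\rangle_Y$ and $\sigma_Y(x)=\langle\sigma(x,\cdot)\rangle_Y$. By definition, $\langle w_Y\rangle_K\langle\sigma_Y\rangle_K\le[w]_{A_2}$ for every cube $K$. Since $w_Y\sigma_Y\ge1$, both $[w_Y]_{A_2}$ and $[\sigma_Y]_{A_2}$ are also at most $[w]_{A_2}$.

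For each $Y$, apply Lemma 4 and then (F2) with $(v_1,v_2)=(\sigma_Y,w_Y)$. Cauchy–Schwarz in $Y$ gives
$$|\langle Vf,g\rangle|\lesssim k^3[w]_{A_2}\Big(\int\sum_Y|Y|\frac{\delta_Y(f(x,\cdot))^2}{\sigma_Y(x)}dx\Big)^{1/2}\Big(\int\sum_Y|Y|\frac{\delta_Y(g(x,\cdot))^2}{w_Y(x)}dx\Big)^{1/2}.$$
By (17) on each slice, this is $\lesssim k^5[w]_{A_2}[w]_{2,2}\le k^5[w]_{A_2}^2$. Summing in (F6) completes the proof. ∎
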